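# The sharp regularity threshold for Peng's G-martingale representation and for path-dependent Bellman equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Peng asked which G-martingales have a second-order term Γ. We answer this on the scale of payoffs that are α-Hölder for the $L^p$ norm of the path: the representation holds for all such payoffs if and only if $\alpha(\frac12+\frac1p)>1$. For Lipschitz payoffs this means $p<2$. Above the threshold we prove an Evans–Krylov theorem for path-dependent Bellman equations. Below it, the increasing process of a generic payoff is purely singular in time. The counterexamples use the maximizing laws that appear in the Buckdahn–He–Li formula for the derivative of a sublinear expectation.

## 1. Introduction

### 1.1 The problem

Let $\Omega$ be the space of continuous paths $[0,1]\to\mathbb R^d$ starting at $0$, with canonical process $B$ and filtration $(\mathcal F_t)$. Let $\Sigma$ be a compact convex set of positive definite matrices with more than one element, and put $G(\gamma)=\frac12\max_{a\in\Sigma}a:\gamma$.

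Let $\mathcal P$ be the set of laws under which $B$ is a martingale with $d\langle B\rangle_t=\hat a_t\,dt$ and $\hat a_t\in\Sigma$. It is weakly compact, and $\hat E=\sup_{Q\in\mathcal P}E_Q$ is Peng's G-expectation [DHP, DNS]. For $a\in\Sigma$, let $P^a$ be the Wiener measure with covariance $a$.

Soner–Touzi–Zhang [STZ1] and Song [S1] proved the decomposition
$$Y^\xi_t:=\hat E_t[\xi]=\hat E[\xi]+\int_0^tZ_s\cdot dB_s-K^\xi_t,\tag{1}$$
where $K^\xi$ is continuous and nondecreasing. We say that $\xi$ has **Peng's representation** if
$$K^\xi_t=\int_0^t\big(G(\Gamma_s)-\tfrac12\Gamma_s:\hat a_s\big)\,ds\quad\text{for some }\Gamma\in M^1_G.\tag{2}$$
Here $M^1_G$ is the completion, under $\hat E\int_0^1|\Gamma_s|ds$, of the adapted step processes with bounded Lipschitz cylinder coefficients.

Peng's question is: for which $\xi$ does (2) hold? See [P] and [PSZ, §2.3]. Formally, $\Gamma$ is the Hessian of the solution of a fully nonlinear path-dependent PDE, so this is also a regularity problem.

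### 1.2 Previous results

* Peng [P] proved (2) for cylinder payoffs and conjectured it for all of $L^2_G$.
* Peng–Song–Zhang [PSZ] obtained a representation on an abstract completion of the cylinder payoffs. Their $\Gamma$ lies in a different space, and the identity holds under strictly interior volatilities.
* Song [S3, Theorem 7.1] recently disproved the unrestricted conjecture. His example is a functional of $\langle B\rangle$, and its $K$ is Lipschitz in time. It leaves open whether $\Gamma$ exists, or $K$ is even absolutely continuous, for Lipschitz or Hölder functionals of the path. A possible singular part of $K$ is the obstruction noted in [STZ2, §3.3], and is circumvented by approximation in [CPT].
* Bouchard–Loeper–Tan [BLT] proved first-order regularity for fully nonlinear path-dependent PDEs with $C^{1+\alpha}$ data. They left open the "(very difficult) question of whether a uniform ellipticity condition can regularize the solution". First-order partial regularity for delay problems is proved in [FFS]. Beyond cylinder data, the general existence theorems for classical solutions that I know of concern linear or semilinear equations [PW, BT].

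### 1.3 New results

For $0<\alpha\le1$ and $1\le p\le\infty$, put
$$\theta=\alpha\Big(\frac12+\frac1p\Big),\qquad [\xi]_{\alpha,p}=\sup_{\omega\ne\omega'}\frac{|\xi(\omega)-\xi(\omega')|}{\|\omega-\omega'\|_p^\alpha}.$$
Let $\mathcal H^{\alpha,p}$ be the Banach space of functionals on $\Omega$ with finite norm $\|\xi\|_\infty+[\xi]_{\alpha,p}$. Put $\mathcal L=\mathcal H^{1,1}$, and let $\mathcal X^{\alpha,p}$ be the closure of $\mathcal L$ in $\mathcal H^{\alpha,p}$. Write $\omega^t=\omega_{\cdot\wedge t}$ and
$$\mathsf d\big((t,\omega),(t',\omega')\big)=|t-t'|^{1/2}+\sup|\omega^t-\omega'^{t'}|.$$

**Theorem 1.**

1. If $\theta>1$, every $\xi\in\mathcal H^{\alpha,p}$ has Peng's representation. Moreover, $Z$ and $\Gamma$ are bounded and Hölder continuous for $\mathsf d$.
2. If $\theta\le1$, some $\xi\in\mathcal H^{\alpha,p}$ does not have Peng's representation.
3. Let $\theta<1$ and $a\in\Sigma$. For all $\xi$ in a dense $G_\delta$ subset of $\mathcal X^{\alpha,p}$, the function $t\mapsto E_{P^a}K^\xi_t$ is strictly increasing, and $dK^\xi$ is $P^a$-a.s. carried by a nonrandom Lebesgue-null set.

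In particular, there are bounded payoffs, Lipschitz for the uniform norm, for which (2) fails under a single Wiener measure even if $\Gamma$ is only required to be measurable.

Part 1 follows from a general regularity theorem. Let $\mathbb D$ be the space of càdlàg paths on $[0,T]$, and put $N_p(\omega)=\|\omega\|_p+|\omega_T|$. Let $W$ be a Brownian motion, and let $\nu$ range over progressively measurable controls with values in a compact metric space $U$. Define
$$u(t,\omega)=\sup_\nu E\Big[\xi(X)+\int_t^Tf(s,X,\nu_s)\,ds\Big],$$
where $X=\omega$ on $[0,t]$ and $dX_s=b(s,X,\nu_s)ds+\sigma(s,X,\nu_s)dW_s$ afterwards. The Hamiltonian is
$$F(t,\omega,z,\gamma)=\sup_{\nu\in U}\big\{\tfrac12\sigma\sigma^\top:\gamma+b\cdot z+f\big\}(t,\omega,\nu).$$
We use Dupire's derivatives: $\partial_tu$ is the right derivative of $h\mapsto u(t+h,\omega^t)$ at $0$, and $\partial_\omega u$ is the gradient of $y\mapsto u(t,\omega+y1_{[t,T]})$ at $0$.

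**Theorem 2.** Let $\theta>1$. Assume that $b,\sigma,f$ are bounded and continuous, that $\sigma\sigma^\top\ge\lambda I$ for some $\lambda>0$, and that for $g\in\{b,\sigma,f\}$,
$$|g(t,\omega,\nu)-g(t',\omega',\nu)|\le L\big(|t-t'|^{1/2}+N_p(\omega^t-\omega'^{t'})\big),\qquad|\xi(\omega)-\xi(\omega')|\le LN_p(\omega-\omega')^\alpha .$$
Then $\partial_tu$, $\partial_\omega u$ and $\partial^2_\omega u$ exist for $t<T$. They are bounded and $\mathsf d$-Hölder on $[0,T']\times\mathbb D$ for each $T'<T$, and
$$\partial_tu+F(t,\omega,\partial_\omega u,\partial_\omega^2u)=0,\qquad|\partial^i_\omega u|\le C(T-t)^{(\alpha-i)/2}\quad(i=1,2).$$

This answers the question of [BLT] for Bellman equations. By Theorem 1(2), the condition $\theta>1$ is optimal. I do not decide whether $K$ must be absolutely continuous when $\theta=1$.

### 1.4 Method

Buckdahn, He and Li [BHL, Lemma 4.4] show that the right derivative of $\hat E[\xi+\varepsilon\zeta]$ at $\varepsilon=0$ is the maximum of $E_Q\zeta$ over the laws that maximize $E_Q\xi$. This is a formula of Danskin type; see also [HJ].

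We apply its elementary lower bound at every starting time $t$. The maximizing laws are then those under which $K$ stops increasing at $t$. A payoff that is small in $\mathcal H^{\alpha,p}$ can detect that moment, and adding it moves almost all of $dK$ onto a small set of times.

Theorem 2 instead uses the perturbation method of Caffarelli [C] and Safonov, applied after freezing the past. Freezing the past is also used in [FFS].

## 2. Above the threshold

### 2.1 An approximation lemma

Fix $(t,x)$ and write $Q_r=[t,t+r^2)\times B_r(x)$. Degrees of polynomials are parabolic, so time has degree two. Coefficients are taken at $(t,x)$.

We use the interior Evans–Krylov theorem for viscosity solutions [Kr, W] in the following form.

**(EK)** There are $\bar\beta\in(0,1)$ and $C_1$, depending only on $d$ and the ellipticity constants, with the following property. Let $\Phi$ be convex and uniformly elliptic with $\Phi(0)=0$, and let $v$ be a bounded continuous viscosity solution of $\partial_sv+\Phi(D^2v)=0$ in $Q_1$. Then $v$ has a Taylor polynomial $q$ of degree two at $(t,x)$. It solves the same equation, and
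$$\sup_{Q_\rho}|v-q|\le C_1\rho^{2+\bar\beta}\sup_{Q_1}|v|\qquad(\rho\le\tfrac12).$$

**Lemma 3.** Let $\Phi$ be convex and uniformly elliptic, and let $\mu\in(1,2)\cup(2,2+\bar\beta)$. Suppose that $|w-w(t,x)|\le D$ on $Q_R$ and $R^2|\Phi(0)|\le D$. Suppose also that for every $r\le R$ there is a solution $v_r$ of $\partial_sv+\Phi(D^2v)=0$ with $|w-v_r|\le D(r/R)^\mu$ on $Q_r$.

Then there is a polynomial $q$ of degree less than $\mu$ such that
$$|w-q|\le CD(r/R)^\mu\quad\text{on }Q_r,\qquad r\le R.$$
Its coefficients of degree $i\ge1$ are bounded by $CDR^{-i}$. If $\mu>2$, then $q$ solves the equation.

*Proof.* Rescale so that $R=D=1$, $(t,x)=0$ and $w(0)=0$. Choose $\rho\le\frac12$ with $C_1\rho^{2+\bar\beta-\mu}\le\frac12$. Put $q_0=-\Phi(0)s$, and let $q_{k+1}$ be the Taylor polynomial of $v_{\rho^k}$. All these polynomials solve the equation.

The function $v_{\rho^k}-q_k$ solves the equation with operator $\Phi(\cdot+D^2q_k)-\Phi(D^2q_k)$, to which (EK) applies. So $e_k=\rho^{-k\mu}\sup_{Q_{\rho^k}}|w-q_k|$ satisfies
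$$e_0\le2,\qquad e_{k+1}\le\tfrac12(e_k+1)+\rho^{-\mu}.$$
Hence $(e_k)$ is bounded. By equivalence of norms on polynomials, the coefficients of degree $i$ of $q_{k+1}-q_k$ are $O(\rho^{k(\mu-i)})$.

For $i<\mu$, the coefficients of $q_k$ therefore converge at this rate, and their limits define $q$. If $\mu<2$, the remaining coefficients of $q_k$ are $O(\rho^{k(\mu-2)})$. In both cases $|q-q_k|\le C\rho^{k\mu}$ on $Q_{\rho^k}$. If $\mu>2$, the equation passes to the limit. ∎

### 2.2 Proof of Theorem 2

Constants depend only on the data. Since $1<\theta\le3\alpha/2$, we have $\alpha>2/3$.

We use the standard dynamic programming principle
$$u(t,\omega)=\sup_\nu E\Big[u(\tau,X)+\int_t^\tau f\,ds\Big]$$
for deterministic $\tau\in[t,T]$. See [CGRR, §2]; Hölder payoffs follow by approximation, and the initial path is a parameter.

**Step 1: stability.** Let $X,X'$ start from $(t,\omega)$ and $(t,\omega')$ with the same control. Doob's and Gronwall's inequalities give $E\sup_{[t,T]}|X-X'|^2\le CN_p(\omega^t-\omega'^t)^2$. As $f$ is bounded and Lipschitz, it is also $\alpha$-Hölder. Therefore
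$$|u(t,\omega)-u(t,\omega')|\le CN_p(\omega^t-\omega'^t)^\alpha.\tag{3}$$

**Step 2: comparison with a Markov problem.** Fix $(t,\omega)$ and put $x=\omega_t$. For $s\ge t$, define
$$\omega^{s,y}=\omega^t+(y-x)1_{[s,T]},\qquad w(s,y)=u(s,\omega^{s,y}).$$
Let $r\le1$, $\tau=t+r^2\le T$ and $(s,y)\in Q_r$. Start $X$ from $(s,\omega^{s,y})$, and put $\Theta=r+\sup_{[s,\tau]}|X-x|$. Uniformly in the control, $E\Theta^2\le Cr^2$.

The paths $X^\tau$ and $\omega^{\tau,X_\tau}$ differ only on $[s,\tau)$, and there by at most $\Theta$. By (3),
$$E|u(\tau,X)-w(\tau,X_\tau)|\le CE(r^{2/p}\Theta)^\alpha\le Cr^{2\theta}.\tag{4}$$
This is where the threshold enters: the error has order greater than two exactly when $\theta>1$.

Let $b_0,\sigma_0,f_0$ be the coefficients frozen at $(t,\omega)$. Along $X$ on $[s,\tau]$, they differ from $b,\sigma,f$ by at most $C\Theta$. Put
$$\bar X=y+\int_s^\tau\sigma_0(\nu)\,dW,\qquad\Delta=X_\tau-\bar X.$$
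Then $E|\Delta|^2\le Cr^4$ and $\big|E[\Delta-\int_s^\tau b_0(\nu)]\big|\le Cr^3$.

For $z\in\mathbb R^d$, the Markovian value function
$$v_r^z(s,y)=\sup_\nu E\Big[w(\tau,\bar X)+\int_s^\tau(f_0+z\cdot b_0)(\nu)\Big]$$
is a continuous viscosity solution of $\partial_sv+F(t,\omega,z,D^2v)=0$. This operator is convex and uniformly elliptic, with constant coefficients. Dynamic programming and (4) give, at each point of $Q_r$,
$$|w-v_r^z|\le Cr^{2\theta}+C(1+|z|)r^3+\sup_\nu E\big|w(\tau,X_\tau)-w(\tau,\bar X)-z\cdot\Delta\big|.\tag{5}$$

For $z=0$, the last term is at most $Cr^{2\alpha}$ by (3). Also $|v_r^0-w(\tau,x)|\le Cr^\alpha$ on $Q_r$. Hence
$$|w-v^0_r|\le Cr^{4/3},\qquad|w-w(t,x)|\le Cr^\alpha\qquad\text{on }Q_r.\tag{6}$$

**Step 3: comparing expansions.** Fix $R\le1$ and $T_1\le T-R^2$. Suppose the conclusion of Lemma 3 holds, with exponent $\mu$ and $D=CR^\alpha$, at every base point with $t\le T_1$. Put $i=\lfloor\mu\rfloor$. We claim that the coefficients of degree $i$ at two such points at distance $\mathsf d$ differ by at most
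$$CR^{\alpha-i}(\mathsf d/R)^{\alpha(\mu-i)/\mu}.\tag{7}$$

Let the points be $(t,\omega)$ and $(t',\omega')$ with $t\le t'$, and put $r=R(\mathsf d/R)^{\alpha/\mu}$. If $r>R/2$, the bound on the coefficients suffices.

Otherwise $\mathsf d\le r$, so $Q_r(t',x')\subset Q_{2r}(t,x)$. On the smaller cylinder, (3) gives $|w-w'|\le C\mathsf d^\alpha=CR^\alpha(r/R)^\mu$. The same bound therefore holds for $|q-q'|$ there. Equivalence of norms gives (7).

**Step 4: first derivatives.** For $t\le T-R^2$, (6) allows us to apply Lemma 3 with $\mu=4/3$ and $D=CR^\alpha$. Thus $Z=\partial_\omega u$ exists, and Step 3 gives
$$|Z|\le CR^{\alpha-1},\qquad|Z(t,\omega)-Z(t',\omega')|\le CR^{\alpha-1}(\mathsf d/R)^{\alpha/4}.\tag{8}$$

**Step 5: second derivatives.** Let $t\le T-2R^2$ and $r\le R$, and take $z=Z(t,\omega)$ in (5). We have $\nabla_yw(\tau,y)=Z(\tau,\omega^{\tau,y})$, and $(\tau,\omega^{\tau,y})$ is at distance $r+|y-x|$ from $(t,\omega)$. By (8), the last term of (5) is at most
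$$CR^{\alpha-1}\sup_\nu E\Big[\Big(\frac{\Theta+|\Delta|}R\Big)^{\alpha/4}|\Delta|\Big]\le CR^{\alpha-1}(r/R)^{\alpha/4}r^2 .$$
With $\beta=\min(\bar\beta/2,\,2\theta-2,\,\alpha/4)$, we obtain $|w-v_r^z|\le CR^\alpha(r/R)^{2+\beta}$ on $Q_r$. Also $R^2|F(t,\omega,z,0)|\le CR^\alpha$.

Lemma 3 now gives an expansion $q$ of order $2+\beta$. Its gradient at $(t,x)$ is $Z(t,\omega)$. Writing $\Gamma=D^2q$, we get
$$\partial_tu=\partial_sq=-F(t,\omega,Z,\Gamma),\qquad|\Gamma|\le CR^{\alpha-2}.$$
By Step 3, $\partial_tu$ and $\Gamma$ are Hölder continuous.

The base paths $\omega$ and $\omega'=\omega+y1_{[t,T]}$ have the same function $w(t,\cdot)$. Comparing their expansions on a ball of radius $|y|$ gives
$$Z(t,\omega')=Z(t,\omega)+\Gamma y+O(|y|^{1+\beta}).$$
Hence $\Gamma=\partial^2_\omega u$. Taking $R^2=\min(1,(T-t)/2)$ gives the stated bounds. ∎

### 2.3 Proof of Theorem 1(1)

Since $p<\infty$, the payoff $\xi$ extends by density to càdlàg paths. Regard it as a functional on $[0,2]$ that ignores times after $1$. Apply Theorem 2 with $T=2$, $U=\Sigma$, $\sigma(a)=a^{1/2}$ and $b=f=0$.

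By [DHP], $Y^\xi_t=u(t,B)$. The derivatives of $u$ are bounded and Hölder on $[0,1]$. The functional Itô formula [CF] states that, under each $Q\in\mathcal P$,
$$du=\partial_tu\,dt+\partial_\omega u\cdot dB+\tfrac12\partial^2_\omega u:d\langle B\rangle .$$
Since $\partial_tu=-G(\Gamma)$, this is (1) and (2).

Each $\Gamma_t$ is bounded, continuous and $\mathcal F_t$-measurable, so it lies in $L^1_G(\Omega_t)$ [DHP]. By tightness of $\mathcal P$,
$$\hat E\sup_{|s-t|\le r}|\Gamma_s-\Gamma_t|\to0\qquad(r\to0).\tag{9}$$
Thus the step approximations of $\Gamma$ converge in $M_G^1$. ∎

## 3. Moving the mass of $dK$

### 3.1 The maximizing laws

From now on all payoffs are bounded and uniformly continuous. Then $Y^\xi_t(\omega)$ is the G-expectation of $\xi$ over continuations of $\omega|_{[0,t]}$, and (1) is its Doob–Meyer decomposition under each $Q\in\mathcal P$.

Fix $P=P^a$, and consider the compact set $\mathcal P_t=\{Q\in\mathcal P:Q=P\text{ on }\mathcal F_t\}$. The representation of conditional G-expectations [STZ1, NH] gives
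$$k_\xi(t):=E_PY^\xi_t=\hat E[\xi]-E_PK^\xi_t=\max_{Q\in\mathcal P_t}E_Q\xi .$$
By (1),
$$E_Q\xi=k_\xi(t)-E_Q[K^\xi_1-K^\xi_t]\qquad(Q\in\mathcal P_t).\tag{10}$$
So the nonempty set of maximizers is
$$\mathcal P_t^\xi=\{Q\in\mathcal P_t:K^\xi_1=K^\xi_t\ \ Q\text{-a.s.}\}.$$

The formula of [BHL], applied to $\mathcal P_t$, and convexity give
$$\max_{Q\in\mathcal P^\xi_t}E_Q\zeta=\lim_{\varepsilon\downarrow0}\frac{k_{\xi+\varepsilon\zeta}(t)-k_\xi(t)}\varepsilon\le k_{\xi+\zeta}(t)-k_\xi(t).\tag{11}$$
Their proof applies unchanged. The quotient is at least $E_Q\zeta$ for $Q\in\mathcal P^\xi_t$. It is at most $E_{Q_\varepsilon}\zeta$ for $Q_\varepsilon\in\mathcal P_t^{\xi+\varepsilon\zeta}$, and every weak limit of the $Q_\varepsilon$ lies in $\mathcal P_t^\xi$.

We now construct a direction $\zeta$ whose derivative (11) cancels the decrease of $k_\xi$ over most of $[0,1]$.

### 3.2 The perturbation lemma

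Let $m,N\ge2$ be integers, and put
$$\varepsilon=1/m,\qquad H=N^{-1},\qquad h=N^{-4},\qquad t_j=jh,\qquad s_j=t_j+(1-\varepsilon)h.$$
Let $I_N=\{j:H\le t_j<1\}$ and $J_N=\bigcup_{j\in I_N}[t_j,s_j]$.

**Lemma 4.** Given $\xi\in\mathcal L$ and $m$, there are a constant $C_*$ and nonnegative $\zeta_N\in\mathcal L$ such that
$$\|\zeta_N\|_\infty\le C_*h,\qquad[\zeta_N]_{\alpha,p}\le C_*h^{1-\theta},\tag{12}$$
and, for all sufficiently large $N$, all $a\in\Sigma$ and all $j\in I_N$,
$$E_{P^a}\big[K^{\xi+\zeta_N}_{s_j}-K^{\xi+\zeta_N}_{t_j}\big]\le\varepsilon h.\tag{13}$$

*Proof.* By Theorem 1(1), $K=K^\xi$ has the form (2) with $\Gamma$ bounded and Hölder.

We use a small parameter $\eta\in(0,1)$ and a large integer $M$, both chosen at the end and independent of $N$. Constants $C$ depend only on $\xi$ and $\Sigma$. Terms $o(1)$ tend to zero as $N\to\infty$, uniformly in the laws and times involved.

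Put $\delta=\varepsilon h/M$. A *cell* is an interval $[n\delta,(n+1)\delta]\subset[0,1]$, and a *window* is a union of consecutive cells.

**Step 1: a Lipschitz estimator of the rate of $K$.** First we approximate $\Gamma$. Put $(S\omega)_t=\rho^{-1}\int_{(t-\rho)^+}^t\omega_s\,ds$ and define, entry by entry,
$$\tilde\Gamma_t(\omega)=\inf_{\omega'}\big\{\Gamma_t(S\omega')+L'\|(\omega-\omega')1_{[0,t]}\|_1\big\}.$$
This process is adapted, bounded by $C$, and $L^1$-Lipschitz uniformly in $t$.

The map $\omega\mapsto\Gamma_t(S\omega)$ is Hölder for $\|\omega1_{[0,t]}\|_1$, uniformly in $t$. Hence $\tilde\Gamma_t\to\Gamma_t\circ S$ uniformly as $L'\to\infty$. Using tightness, choose $\rho$ small and then $L'$ large so that $\hat E\sup_t|\tilde\Gamma_t-\Gamma_t|\le\eta$.

Next choose $\psi\in C_c^\infty(0,1)$ with $0\le\psi\le1$ and $\int_0^1(1-\psi^2)\le\eta$. Set
$$X_n=-\delta^{-3/2}\int\psi'(s/\delta-n)B_s\,ds=\delta^{-1/2}\int\psi(s/\delta-n)\,dB_s .$$
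Let $\pi$ be the projection onto the ball of radius $\eta^{-1/2}$, and put
$$V_n=\pi(X_n)\pi(X_n)^\top,\qquad c_n=G(\tilde\Gamma_{n\delta})-\tfrac12\tilde\Gamma_{n\delta}:V_n .$$
For a window $[s,t]$, let $c[s,t]$ be the average of $c_n$ over its cells. It estimates the true rate $\bar c[s,t]=(K_t-K_s)/(t-s)$.

We have $|c_n|\le C_\eta$ and
$$|c_n(\omega)-c_n(\omega')|\le C_\eta\Big(\|\omega-\omega'\|_1+\delta^{-3/2}\int_{n\delta}^{(n+1)\delta}|\omega-\omega'|\Big).$$
Averaging and applying Hölder's inequality gives
$$|c[s,t](\omega)-c[s,t](\omega')|\le C_\eta\,\delta^{-1/2}(t-s)^{-1/p}\|\omega-\omega'\|_p.\tag{14}$$

**Step 2: its accuracy.** For a grid time $t$, call a window *$t$-good* if either

* its length is at least $H$, or
* its length is at least $\varepsilon h$ and $t$ is one of its endpoints.

Let $\mathcal E_t$ be the maximum of $|c-\bar c|$ over the $t$-good windows. We claim that
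$$\hat E\,\mathcal E_t\le C(\eta+M^{-1/2})+o(1).\tag{15}$$

Fix $Q\in\mathcal P$, and let $\bar a_n$ be the average of $\hat a$ over cell $n$. The Burkholder inequality gives $E_Q[|X_n|^4\mid\mathcal F_{n\delta}]\le C$. Also $|V_n-X_nX_n^\top|\le\eta|X_n|^4$. By the Itô isometry and the choice of $\psi$,
$$\big|E_Q[\bar a_n-V_n\mid\mathcal F_{n\delta}]\big|\le C\eta,\qquad E_Q|\bar a_n-V_n|^2\le C.\tag{16}$$

Let $D_n$ be $\frac12\tilde\Gamma_{n\delta}:(\bar a_n-V_n)$ minus its conditional mean given $\mathcal F_{n\delta}$. These are martingale differences with $E_QD_n^2\le C$. By (2), (9) and (16),
$$c_n-\bar c[n\delta,(n+1)\delta]=D_n+e_n,\qquad E_Q\max_n|e_n|\le C\eta+o(1).$$

By Doob's inequality, the largest absolute sum of the $D_n$ over subwindows of a fixed block of $k$ cells has expectation at most $C\sqrt k$. Windows of length at least $H$ therefore contribute at most $C\sqrt\delta/H\le C/N$.

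The windows with endpoint $t$ and between $2^kM$ and $2^{k+1}M$ cells lie in one block of at most $2^{k+2}M$ cells. They contribute at most $C(2^kM)^{-1/2}$. Summing over $k\ge0$ proves (15).

**Step 3: the perturbation.** For $i\in I_N$, put
$$\ell_i=\min\{c[t_l,s_i]:t_i-H\le t_l\le t_i\},\qquad r_i=\max\{c[s_i,t_l]^+:s_i<t_l\le1\},$$
and define
$$\zeta=\zeta_N=(1-\varepsilon)h\,\max_{i\in I_N}(\ell_i-r_i)^+ .$$
Thus $\zeta$ rewards a drop in the rate of $K$ at one of the times $s_i$.

Clearly $0\le\zeta\le C_*h$. Every window used has length at least $\varepsilon h$, and maxima and minima preserve Lipschitz constants. By (14), $\zeta\in\mathcal L$, and its $L^p$-Lipschitz constant is at most $C_*h^{1/2-1/p}$. Interpolating between these two bounds gives (12).

Fix $a\in\Sigma$, and put
$$\kappa_t=G(\Gamma_t)-\tfrac12a:\Gamma_t,\qquad\varpi=\sup_{|s-t|\le3H}|\kappa_s-\kappa_t|,\qquad\mathsf e=\max_t\hat E[2\mathcal E_t+\varpi].$$
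Under any $Q\in\mathcal P_t$, we have $dK_s=\kappa_s\,ds$ on $[0,t]$. By (9) and (15), $\mathsf e\le C(\eta+M^{-1/2})+o(1)$, uniformly in $a$.

**Step 4: lower bound at $s_j$.** Let $Q\in\mathcal P^\xi_{s_j}$. Under $Q$, the process $K$ is constant after $s_j$. All windows in $\ell_j$ and $r_j$ are $s_j$-good, so
$$r_j\le\mathcal E_{s_j},\qquad\ell_j\ge\bar c[t_j,s_j]-\varpi-\mathcal E_{s_j}.$$
Hence $\zeta\ge K_{s_j}-K_{t_j}-h(2\mathcal E_{s_j}+\varpi)$, $Q$-a.s. By (11),
$$k_{\xi+\zeta}(s_j)\ge k_\xi(s_j)+E_P[K_{s_j}-K_{t_j}]-h\mathsf e=k_\xi(t_j)-h\mathsf e.\tag{17}$$

**Step 5: upper bound at $t_j$.** Let $Q\in\mathcal P_{t_j}$ be arbitrary, and let $i\in I_N$.

If $i\ge j$, the window $[t_j\vee(t_i-H),\,s_i]$ occurs in $\ell_i$. It is $t_j$-good, lies in $[t_j,1]$, and has length at least $(1-\varepsilon)h$. Since $r_i\ge0$,
$$\ell_i-r_i\le\frac{K_1-K_{t_j}}{(1-\varepsilon)h}+\mathcal E_{t_j}.$$

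If $i<j$, use the window $[t_i-H,\,s_i]$ in $\ell_i$ and the window $[s_i,\,t_j\wedge(t_{i+1}+H)]$ in $r_i$. Both are $t_j$-good. Their union is a subinterval of $[0,t_j]$ of length at most $3H$. Hence
$$\ell_i-r_i\le\varpi+2\mathcal E_{t_j}.$$

Together these give $\zeta\le K_1-K_{t_j}+h(2\mathcal E_{t_j}+\varpi)$, $Q$-a.s. Take expectations, add (10), and maximize over $Q$:
$$k_{\xi+\zeta}(t_j)\le k_\xi(t_j)+h\mathsf e.\tag{18}$$

The left side of (13) equals $k_{\xi+\zeta}(t_j)-k_{\xi+\zeta}(s_j)$. By (17) and (18), it is at most $2h\mathsf e$. Choose $\eta$ and $M$ so that $2\mathsf e\le\varepsilon$ for all large $N$. ∎

## 4. Below and at the threshold

We need one auxiliary payoff. Given $a\in\Sigma$, choose $b\in\Sigma$ and $e\in\mathbb R^d$ with $e^\top ae\ne e^\top be$. Choose $\phi\in C_c^\infty(0,1)$ with $\int\phi^2=1$. For $[s,s+h]\subset[0,1]$, put
$$g_{s,h}=\pm\cos\Big(h^{-1/2}\int\phi\Big(\frac{r-s}h\Big)\,e\cdot dB_r\Big),$$
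defined pathwise by integration by parts. This payoff lies in $\mathcal L$, is $\mathcal F_{s+h}$-measurable, and satisfies $[g_{s,h}]_{\alpha,p}\le Ch^{-\theta}$.

If $\hat a$ equals a constant $a'$ on $[s,s+h]$, then $g_{s,h}$ is independent of $\mathcal F_s$ and has mean $\pm\exp(-e^\top a'e/2)$. Choose the sign so that the mean for $b$ exceeds the mean for $a$ by some $c_0>0$.

### 4.1 Proof of Theorem 1(3)

Let $\theta<1$ and $P=P^a$. Define a finite atomless measure by $\mu_\xi(J)=E_P\int_JdK^\xi$. Its value $k_\xi(s)-k_\xi(t)$ on an interval $[s,t]$ is continuous in $\xi$ for the supremum norm.

**Singularity.** Let $O_m$ be the set of $\xi\in\mathcal X^{\alpha,p}$ for which some finite union of intervals $J$ satisfies
$$\big|[0,1]\setminus J\big|<2/m,\qquad\mu_\xi(J)<2/m .$$
This set is open. For $\xi\in\mathcal L$, Lemma 4 gives $\xi+\zeta_N\in O_m$ for large $N$, with $J=J_N$. Since $\theta<1$, (12) gives $\zeta_N\to0$ in $\mathcal X^{\alpha,p}$. So $O_m$ is dense.

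Let $\xi\in\bigcap_mO_m$, and let $J^n$ be a corresponding set for $m=2^n$. By the Borel–Cantelli lemma, $\mathcal N=\limsup_n([0,1]\setminus J^n)$ is Lebesgue-null. Its complement $\liminf_nJ^n$ is $\mu_\xi$-null. Hence $dK^\xi$ is $P$-a.s. carried by $\mathcal N$.

**Strict increase.** For rationals $s<t$, the set $O_{s,t}=\{\xi:\mu_\xi([s,t])>0\}$ is open. To see that it is dense, take $\xi\in\mathcal L$ and put $\zeta=Ah\,g_{s,h}$, where $A>0$ and $h<t-s$. Then $Y^{\xi+\zeta}_{s+h}=Y^\xi_{s+h}+\zeta$.

Let $Q$ have covariance $a$ until time $s$ and $b$ afterwards. The process $Y^{\xi+\zeta}$ is a $Q$-supermartingale, and $K^\xi$ has a bounded density. Therefore
$$k_{\xi+\zeta}(s)\ge E_Q[Y^\xi_{s+h}+\zeta]\ge k_\xi(s)-Ch+E_Q\zeta,$$
whereas $k_{\xi+\zeta}(s+h)\le k_\xi(s)+E_P\zeta$. So $\mu_{\xi+\zeta}([s,t])\ge(Ac_0-C)h$.

Fix $A>C/c_0$ and let $h\to0$. Then $\zeta\to0$ in $\mathcal X^{\alpha,p}$, which proves density.

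Baire's theorem, applied to all the sets $O_m$ and $O_{s,t}$, completes the proof. ∎

### 4.2 Proof of Theorem 1(2)

Let $\theta\le1$. The perturbations in Lemma 4 are now bounded in $\mathcal H^{\alpha,p}$, though they need not be small. We let the quadratic variation up to time $\frac12$ select one of them. A selector of this kind appears in [S3, Theorem 7.1]. The oscillation test at the end is also due to Song [S2, S3].

Put $\xi_0=g_{1/2,1/2}$, $a_n=a+(b-a)/(n+1)$ and $P_n=P^{a_n}$ for $n\ge1$. There is $c>0$ with $E_{P^b}\xi_0-E_{P_n}\xi_0\ge c$ for all $n$. Fix $m\ge2$ with $\varepsilon=1/m<c/2$.

**The selectors.** The numbers $v_n=e^\top a_ne/2$ are strictly monotone. Choose $\rho_n>0$ with $|v_l-v_n|\ge3\rho_n$ for all $l\neq n$.

By (16), the $\mathcal F_{1/2}$-measurable functional $\delta\sum_{i\delta<1/2}e^\top V_ie\in\mathcal L$, with $1/(2\delta)$ an integer, approximates $\langle e\cdot B\rangle_{1/2}$ within $C(\eta+\sqrt\delta)$ in every $L^1(Q)$. So we can choose such a functional $U_n$ with
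$$\sup_{Q\in\mathcal P}Q\big(|U_n-\langle e\cdot B\rangle_{1/2}|>\rho_n\big)\le2^{-n-1}.$$
Define
$$\chi_n=1\wedge\big(2-|U_n-v_n|/\rho_n\big)^+\in\mathcal L,\qquad A_n=\{\chi_n=1,\ \chi_l=0\text{ for all }l\ne n\}.$$
Then $A_n\in\mathcal F_{1/2}$ and $P_n(A_n)\ge1-\sum_{l\ge1}2^{-l-1}=\frac12$.

**The payoff.** Apply Lemma 4 to $\xi_0$ and $m$. Choose even integers $N_n\to\infty$ so large that (13) holds and $\|\zeta_{N_n}\|_\infty[\chi_n]_{\alpha,p}\le1$. Then $[\chi_n\zeta_{N_n}]_{\alpha,p}\le C_*+1$, so
$$\xi=\xi_0+\sup_n\chi_n\zeta_{N_n}\in\mathcal H^{\alpha,p}.$$
On $A_n$ we have $Y^\xi_t=Y_t^{\xi_0+\zeta_{N_n}}$ for all $t\ge\frac12$. Hence (13) gives
$$E_{P_n}\Big[1_{A_n}\int_{1/2}^11_{J_{N_n}}\,dK^\xi\Big]\le\frac\varepsilon2.\tag{19}$$
Moreover, $Y^\xi_{1/2}\ge E_{P^b}\xi_0$, and $\xi_0$ is independent of $A_n$ under $P_n$. Therefore
$$E_{P_n}\big[1_{A_n}(K^\xi_1-K^\xi_{1/2})\big]=E_{P_n}\big[1_{A_n}(Y^\xi_{1/2}-\xi)\big]\ge\frac c2-o(1).\tag{20}$$

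**The contradiction.** Suppose that (2) holds with $\Gamma\in M^1_G$. Under $P_n$ we have $dK^\xi_t=(G(\Gamma_t)-\frac12a_n:\Gamma_t)\,dt$. We claim that
$$E_{P_n}\Big|\int_{1/2}^1\big(1_{J_{N_n}}(t)-(1-\varepsilon)\big)\big(G(\Gamma_t)-\tfrac12a_n:\Gamma_t\big)\,dt\Big|\to0.\tag{21}$$
The first factor is periodic, with mean zero and period $N_n^{-4}$. So (21) holds if $\Gamma$ is a bounded step process. Its left side is Lipschitz in $\Gamma\in M_G^1$, uniformly in $n$, so it holds in general.

Combining (19), (20) and (21) gives $(1-\varepsilon)c\le\varepsilon$. This contradicts $\varepsilon\le\frac12$ and $\varepsilon<c/2$. ∎

## References

* [BHL] R. Buckdahn, B. He, J. Li, *Mean field stochastic control under sublinear expectation*, arXiv preprint, November 2022.
* [BLT] B. Bouchard, G. Loeper, X. Tan, *Approximate viscosity solutions of path-dependent PDEs and Dupire's vertical differentiability*, arXiv:2107.01956.
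* [BT] B. Bouchard, X. Tan, *On the regularity of solutions of some linear parabolic path-dependent PDEs*, arXiv:2310.04308.
* [C] L. Caffarelli, *Interior a priori estimates for solutions of fully non-linear equations*, Ann. of Math. 130 (1989).
* [CF] R. Cont, D.-A. Fournié, *Functional Itô calculus and stochastic integral representation of martingales*, Ann. Probab. 41 (2013).
* [CGRR] A. Cosso, F. Gozzi, M. Rosestolato, F. Russo, *Path-dependent Hamilton–Jacobi–Bellman equation: uniqueness of Crandall–Lions viscosity solutions*, arXiv:2107.05959.
* [CPT] J. Cvitanić, D. Possamaï, N. Touzi, *Dynamic programming approach to principal-agent problems*, arXiv:1510.07111.
* [DHP] L. Denis, M. Hu, S. Peng, *Function spaces and capacity related to a sublinear expectation: application to G-Brownian motion paths*, Potential Anal. 34 (2011).
* [DNS] Y. Dolinsky, M. Nutz, H. M. Soner, *Weak approximation of G-expectations*, Stochastic Process. Appl. 122 (2012).
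* [FFS] F. de Feo, S. Federico, A. Święch, *Optimal control of stochastic delay differential equations and applications to path-dependent financial and economic models*, arXiv:2302.08809.
* [HJ] M. Hu, S. Ji, *Stochastic maximum principle for stochastic recursive optimal control problem under volatility ambiguity*, SIAM J. Control Optim. 54 (2016).
* [Kr] N. V. Krylov, *Boundedly nonhomogeneous elliptic and parabolic equations*, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).
* [NH] M. Nutz, R. van Handel, *Constructing sublinear expectations on path space*, Stochastic Process. Appl. 123 (2013).
* [P] S. Peng, *G-Brownian motion and dynamic risk measure under volatility uncertainty*, arXiv:0711.2834.
* [PSZ] S. Peng, Y. Song, J. Zhang, *A complete representation theorem for G-martingales*, arXiv:1201.2629.
* [PW] S. Peng, F. Wang, *BSDE, path-dependent PDE and nonlinear Feynman–Kac formula*, Sci. China Math. 59 (2016).
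* [S1] Y. Song, *Some properties on G-evaluation and its applications to G-martingale decomposition*, arXiv:1001.2802.
* [S2] Y. Song, *Properties of G-martingales with finite variation and the application to G-Sobolev spaces*, arXiv:1607.00616.
* [S3] Y. Song, *Predictability and uniqueness of finite-variation decompositions under G-expectation*, arXiv:2612.08609.
* [STZ1] H. M. Soner, N. Touzi, J. Zhang, *Martingale representation theorem for the G-expectation*, arXiv:1001.3802.
* [STZ2] H. M. Soner, N. Touzi, J. Zhang, *Wellposedness of second order backward SDEs*, arXiv:1003.6053.
* [W] L. Wang, *On the regularity theory of fully nonlinear parabolic equations II*, Comm. Pure Appl. Math. 45 (1992).
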